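\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Failure of equidistribution on suspended cat maps]{Failure of equidistribution for eigenfunctions on suspensions of cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We test the quantum unique ergodicity conjecture of Rudnick and Sarnak on three-manifolds built from cat maps. We show that it is false if compactness is replaced by finite volume: the figure-eight knot complement has a smooth complete metric of finite volume and strictly negative sectional curvature with a uniformly bounded sequence of eigenfunctions concentrating on a Lagrangian submanifold. We also construct a closed manifold, negatively curved except on the planes tangent to finitely many closed geodesics, on which even the position densities $|\phi|^2\,d\vol$ fail to equidistribute, for every choice of eigenbasis.
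\end{abstract}

\maketitle

\section{Introduction}

Quantized cat maps are studied mainly as models for the Laplacian on a negatively curved manifold, but they have two features that are not expected of the Laplacian. First, their eigenfunctions can be uniformly bounded, as Kurlberg \cite{K} showed for Hecke eigenfunctions at prime level, whereas Berry's random wave model \cite{Berry} predicts Gaussian values. Second, their eigenfunctions can fail to equidistribute \cite{FND,Kel1}. In contrast, Rudnick and Sarnak \cite{RS} conjectured that on a compact manifold of negative curvature, the measures $|\phi|^2\,d\vol$ attached to $L^2$-normalized eigenfunctions tend to normalized volume as the eigenvalue grows. The phase space form of this \emph{quantum unique ergodicity} (QUE) conjecture asserts that Liouville measure is the only semiclassical measure.

In this paper we use cat maps to construct Riemannian manifolds on which these features occur. Our first result shows that QUE does not extend to finite volume.

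\begin{thm}\label{thm:cusp}
Let $A\in SL_2(\Z)$ have trace greater than $2$, and let $M$ be the mapping torus of $A$ acting on $T^2\setminus\{0\}$. There is a smooth complete metric on $M$, of finite volume and with all sectional curvatures strictly negative, and a sequence of $L^2$-eigenvalues $\lambda_k\to\infty$ with the following property. Any $L^2$-normalized eigenfunctions $\phi_k$ with these eigenvalues satisfy
$$
\|\phi_k\|_\infty\le\sqrt{2/\vol(M)},
$$
and their semiclassical measures are probability measures carried by a fixed three dimensional submanifold of $S^*M$. The metric may be chosen to have bounded curvature, or alternatively to have discrete spectrum.
\end{thm}

{\em Remark:} For $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ the manifold is the figure-eight knot complement.

The eigenfunctions in Theorem~\ref{thm:cusp} are explicit, and they do equidistribute on $M$ itself. Violating the original, position space form of the conjecture takes an indirect argument, which we carry out on a closed manifold.

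\begin{thm}\label{thm:closed}
There is a closed three-manifold $M$ with a smooth metric $g$ and a finite union $\Gamma$ of closed geodesics such that:
\begin{enumerate}
\item the sectional curvature is strictly negative on every plane that does not contain a nonzero tangent vector of $\Gamma$;
\item there are eigenvalues $\lambda_j\to\infty$ and a function $F\in C^\infty(M)$ with mean value $1$ such that
$$
\int_M F\,|\phi_j|^2\,d\vol\longrightarrow0
$$
for every choice of $L^2$-normalized eigenfunctions $\phi_j$ with eigenvalues $\lambda_j$.
\end{enumerate}
\end{thm}

{\em Remark:} By (1), the curvature is nonpositive and every geodesic not contained in $\Gamma$ has rank one. The geodesic flow is therefore ergodic \cite{BB,Burns}, so almost all eigenfunctions do equidistribute.

Theorem~\ref{thm:closed} has a consequence within the class of manifolds covered by the conjecture: no rate of equidistribution can depend only on $C^\infty$ bounds for the metric.

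\begin{thm}\label{thm:uniform}
With $M,g,F$ as in Theorem~\ref{thm:closed}, there are metrics $g_j$ of strictly negative sectional curvature, converging to $g$ in $C^\infty$, and normalized eigenfunctions $\phi_j$ of $g_j$ with eigenvalues tending to infinity, such that $\int_M F|\phi_j|^2\,d\vol_{g_j}\to0$.
\end{thm}

These results do not disprove the Rudnick--Sarnak conjecture, and in Theorem~\ref{thm:cusp} the curvature is not bounded away from zero. The metrics of Theorems~\ref{thm:cusp} and~\ref{thm:closed} have smooth foliations by geodesics, which cannot exist on a closed manifold of strictly negative curvature \cite{Zeg}.

\subsection{Comparison with earlier examples}

QUE is known for Hecke eigenfunctions on arithmetic surfaces, by Lindenstrauss \cite{Lin} in the compact case and, together with work of Soundararajan \cite{Sound}, on the modular surface. On closed manifolds of negative curvature, semiclassical measures have positive entropy \cite{An}, and in dimension two they have full support \cite{DJN}.

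The closest negative results for Laplacians are those of Hassell, and Hassell and Hillairet \cite{Has}, following Donnelly \cite{Don}. They concern ergodic surfaces that contain a flat rectangle or cylinder, such as the stadium. For scarring of the stadium in position space, see the recent preprint of Li and Liu \cite{LL}. These arguments start from the bouncing ball quasimodes of the flat part. Our manifolds have no flat part.

The mechanism here is closer to that of Kelmer \cite{Kel1,Kel2}, who showed that eigenfunctions of higher dimensional cat maps, and of certain perturbations of them, can concentrate on invariant submanifolds. We begin with the singular solvable metric on a mapping torus (see \cite{CT}), whose suspension flow gives an invariant Lagrangian submanifold. Near the singular orbits we slow the flow down, much as Katok \cite{Kat} and Gerber and Katok \cite{GK} do for surface maps. The metric then has planes of positive curvature, and we remove them while keeping the suspension flow geodesic. For Theorem~\ref{thm:closed} we deform the metric further, so that this flow no longer preserves volume but still carries quasimodes whose error is smaller than the mean level spacing. We pass to true eigenfunctions by adapting Hassell's spectral flow argument \cite{Has}.

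\section{Background}

\subsection{Notation}

Let $t:M\to\R/L\Z$ be a fibration of a three-manifold with connected oriented fibers. Vectors tangent to the fibers are called vertical. A \emph{pair} $(h,X)$ consists of a smooth metric $h=\ip{\cdot}{\cdot}$ on the fibers and a vector field $X$ with $dt(X)=1$. The symbols $\nabla$, $\dv$, $\Delta=\dv\nabla$ and $dA$ refer to $h$, and $-\kappa$ is the Gauss curvature of $h$. The pair is \emph{incompressible} if $X$ preserves the measure $d\mu=dt\,dA$.

For $\epsilon>0$, let $g_\epsilon$ be the metric that restricts to $h$ on the fibers and has $\epsilon X$ as their unit normal. Since $|dt|=\epsilon$ is constant, the orbits of $X$ are geodesics. Hence
$$
\Lambda=\{(m,\pm\epsilon^{-1}dt):m\in M\}\subset S^*M
$$
is invariant under the geodesic flow, which acts on its two components as the flow of $\pm\epsilon X$. For an incompressible pair,
\begin{equation}\label{eq:lap}
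\Delta_{g_\epsilon}=\epsilon^2X^2+\Delta .
\end{equation}
For standard facts on semiclassical measures we refer to \cite{Zw}.

\subsection{Curvature}

A dot denotes the Lie derivative along $X$. Define a symmetric endomorphism $U$ of the vertical bundle by $\dot h=2\ip{U\cdot}{\cdot}$. Incompressibility means that $\tr U=0$.

Every tangent plane has a $g_\epsilon$-orthonormal basis $e,\ \alpha X+\beta e'$, where $e,e'$ are vertical and orthonormal. Put
$$
R_1=\ip{(\dot U+U^2)e}{e},\qquad R_2=\ip{(\nabla_eU)e'-(\nabla_{e'}U)e}{e}.
$$
The shape operator of the fibers is $\epsilon U$. By the Riccati, Codazzi and Gauss equations, the sectional curvature of the plane is given by
\begin{equation}\label{eq:sec}
-\sec=Q+\epsilon^2\beta^2\det U,\qquad Q=R_1\alpha^2-2R_2\alpha\beta+\kappa\beta^2 .
\end{equation}
The quadratic form $Q$ does not depend on $\epsilon$. In the following situation it becomes very simple.

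\begin{lem}\label{lem:static}
Suppose that in a local product chart $h$ is independent of $t$ and $X=\partial_t+V$, where $V=\nabla S$ and $S$ is independent of $t$. With $W=\frac12|V|^2$ we have $U=\nabla^2S$ and
$$
Q=\alpha^2\,\nabla^2W(e,e)+\kappa\big(\beta+\alpha\ip{V}{e'}\big)^2 .
$$
\end{lem}

\begin{proof}
Here $U=\nabla V$, and so $\dot U=\nabla_VU$. If $R$ is the curvature tensor of $h$, then $(\nabla_\xi U)\xi'-(\nabla_{\xi'}U)\xi=R(\xi,\xi')V$. This gives $R_2=-\kappa\ip{V}{e'}$. Since $\nabla W=UV$, it also gives
$$
\nabla^2W(e,e)=\ip{(\nabla_VU)e+R(e,V)V+U^2e}{e}=R_1-\kappa\ip{V}{e'}^2 .
$$
Substitute these in \eqref{eq:sec}.
\end{proof}

We shall use the next observation twice.

\begin{lem}\label{lem:compact}
Let $f_\delta=f_0+\delta f_1+O(\delta^2)$ uniformly on a compact space, with $f_0,f_1$ continuous. If $f_0\ge0$, and $f_1>0$ wherever $f_0=0$, then $f_\delta>0$ everywhere for all small $\delta>0$.
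\end{lem}

\begin{proof}
The function $f_1$ has a positive lower bound on a neighborhood of $\{f_0=0\}$, and $f_0$ has one on its complement.
\end{proof}

\subsection{Classical dynamics}

Let $A$ have eigenvalues $e^{\pm L}$, and choose linear coordinates in which $A(x,y)=(e^Lx,e^{-L}y)$. We use a closed flat surface $\Sigma$, a homeomorphism $f$ of $\Sigma$, and a finite invariant set $Z$ of points with cone angle $p\pi$. There are two cases.

In the \emph{cusped case}, $\Sigma=T^2$, $f=A$, $Z=\{0\}$ and $p=2$.

For the \emph{closed case}, consider $T^2/\pm1$, a sphere with four cone points of angle $\pi$. Make it an orbifold by giving the image of $0$ order $3$ and the other cone points order $2$. Its Euler characteristic is $-1/6$. Its fundamental group is therefore Fuchsian and has a torsion free characteristic subgroup of finite index. Let $\Sigma$ be the corresponding cover and $G$ the deck group. Then $A$ lifts to a homeomorphism $f$ normalizing $G$. The lifted flat metric is singular only on the set $Z$ above $0$, where $p=3$. The group $G$ is transitive on $Z$, and the stabilizers consist of rotations and have order $3$.

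In both cases, let $\overline M$ be the quotient of $\Sigma\times\R$ by $(m,t+L)\sim(f(m),t)$, and let $\Gamma$ be the image of $Z\times\R$. Put $M=\overline M\setminus\Gamma$ in the cusped case and $M=\overline M$ in the closed case. Off $\Gamma$ we have the incompressible pair
\begin{equation}\label{eq:sol}
h=e^{2t}dx^2+e^{-2t}dy^2,\qquad X=\partial_t .
\end{equation}
In the charts $(\zeta,t)$, where $\zeta=e^tx+ie^{-t}y$, this pair reads $h=|d\zeta|^2$ and $X=\partial_t+\nabla S$, with $S=\frac12\operatorname{Re}\zeta^2$. Hence $Q=\alpha^2$.

Near $\Gamma$ we center the coordinates at $Z$ and write
$$
\zeta=e^{\sigma+i\varphi},\quad \varphi\in\R/p\pi\Z,\qquad z=\zeta^{2/p}.
$$
The coordinate $z$ is defined up to a $p$-th root of unity, and the charts $(z,t)$ define the smooth structure of $\overline M$ along $\Gamma$. The functions $\sigma$ and $S=\frac12\operatorname{Re}z^p$ do not depend on the choice of root. In the closed case, it makes sense to call an object on $M$ fiberwise $G$-invariant, since $f$ normalizes $G$.

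\section{Proof of Theorem~\ref{thm:cusp}}

In the first two subsections we treat the cusped and closed cases together.

\subsection{The metric near $\Gamma$}

Fix $\sigma_3<\sigma_2<\sigma_1$ so negative that the coordinates above are valid for $\sigma<\sigma_1+1$, and let $N_i=\{\sigma<\sigma_i\}\subset M$. Choose a smooth function $u(\sigma)$ such that $u=\sigma$ for $\sigma\ge\sigma_1$ and $0<u''\le\frac12$ for $\sigma<\sigma_1$. Near $-\infty$ we require that, up to an additive constant, $u$ equals
$$
\text{(i) }-\log|\sigma|,\qquad\text{(ii) }-\log(|\sigma|\log|\sigma|),\qquad\text{or (iii) }\tfrac23\sigma+e^{4\sigma/3}.
$$
We use (i) or (ii) in the cusped case and (iii) in the closed case. Such a $u$ exists because in each case $u'$ has a limit less than $1$ at $-\infty$. Put $v=u'\in(0,1]$.

In $N_1$, replace \eqref{eq:sol} by
$$
h=e^{2u}(d\sigma^2+d\varphi^2),\qquad X=\partial_t+V,\quad V=\nabla S ,
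$$
where $\partial_t$ refers to the chart $(z,t)$ and the gradient is that of the new $h$. The function $S=\frac12e^{2\sigma}\cos2\varphi$ is still harmonic, so the pair is incompressible. In case (iii), $h$ is a constant multiple of $e^{2|z|^2}|dz|^2$ near $z=0$, so the pair is smooth across $\Gamma$.

We have $\kappa=v'e^{-2u}>0$ in $N_1$, and $W=\frac12e^{4\sigma-2u}$. Put $\omega=e^{2\sigma-2u}$, which is at most $1$ because $v\le1$. The eigenvalues of $\nabla^2W$ are
\begin{align*}
e^{-2u}(W''-vW')&=\omega^2\big((2-v)(4-3v)-v'\big),\\
e^{-2u}vW'&=\omega^2v(2-v).
\end{align*}
In the frame $e^{-u}\partial_\sigma,e^{-u}\partial_\varphi$, the first row of the traceless matrix $U$ is
$$
e^{-2u}(S_{\sigma\sigma}-vS_\sigma,\ S_{\sigma\varphi}-vS_\varphi)=(2-v)\,\omega\,(\cos2\varphi,\,-\sin2\varphi).
$$
Consequently
\begin{equation}\label{eq:hess}
\nabla^2W(e,e)\ge\tfrac12v\omega^2,\qquad 0\ge\det U\ge-4\omega^2 .
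\end{equation}

Write $\gamma=\beta+\alpha\ip{V}{e'}$, so that $\beta^2\le2\gamma^2+2\alpha^2|V|^2$. By \eqref{eq:sec}, \eqref{eq:hess} and Lemma~\ref{lem:static},
$$
-\sec\ge\omega^2\big(\tfrac12v-8\epsilon^2|V|^2\big)\alpha^2+(\kappa-8\epsilon^2)\gamma^2 .
$$
In all three cases, $\kappa$ has a positive lower bound on $N_3$ and $|V|^2/v$ is bounded there. Hence for small $\epsilon$,
\begin{equation}\label{eq:inner}
-\sec\ge\tfrac14v\omega^2\alpha^2+\tfrac12\kappa\gamma^2\qquad\text{on }N_3 .
\end{equation}

\subsection{Spreading the curvature}

Outside $N_1$ the vertical planes still have curvature $+\epsilon^2$. We correct this by moving a little of the negative curvature of $h$ out of $N_2$.

\begin{prop}\label{prop:pair}
There are an incompressible pair on $M$, equal to the preceding one on $N_3$, and constants $c_0,\epsilon_0>0$, such that for $0<\epsilon\le\epsilon_0$ we have \eqref{eq:inner} and
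$$
-\sec\ge c_0(\alpha^2+\beta^2)\qquad\text{on }M\setminus N_3 .
$$
In the closed case the pair is $G$-invariant.
\end{prop}

\begin{proof}
We first find a smooth function $w$ that vanishes near $\overline{N_3}$, has mean zero on each fiber, and satisfies $\Delta w>0$ outside $N_2$. The fibers of $\overline M$ form a smooth family of compact Riemann surfaces, and the operator $w\mapsto\Delta w\,dA$ depends only on their conformal structure. Choose a smooth fiberwise two-form on $\overline M$ that is positive on $M\setminus N_3$ and has integral zero on each fiber. It equals $\Delta w_0\,dA$ for a smooth function $w_0$. Multiply $w_0$ by a cutoff that vanishes near $\overline{N_3}$ and equals $1$ near $M\setminus N_2$. Then correct the fiber means by a function supported in $N_2\setminus\overline{N_3}$. This gives $w$.

Since the flow of $X$ preserves $dA$, the function $Xw$ also has mean zero on each fiber. It has compact support in $M\setminus\overline{N_3}$, whose fibers are connected. So there is a vertical field $Y$ with compact support in $M\setminus\overline{N_3}$ and $\dv Y=-Xw$. To see this, solve locally in $t$ using the Poincar\'e lemma with compact supports, and patch with a partition of unity in $t$. In the closed case we average $w$, and then $Y$, over $G$.

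Now put
$$
h_\delta=(1+\delta w)h,\qquad X_\delta=X+\frac{\delta Y}{1+\delta w}.
$$
The $\mu$-divergence of $(1+\delta w)X_\delta$ is $\delta(Xw+\dv Y)=0$, so this pair is incompressible.

Let $Q_\delta$ be its form \eqref{eq:sec}, evaluated on the rescaled frames. Regard $Q_\delta$ as a function on the compact set of all $(e,e',\alpha,\beta)$ over $M\setminus N_3$ with $\alpha^2+\beta^2=1$. By Lemma~\ref{lem:static} and \eqref{eq:hess}, $Q_0\ge0$, and $Q_0$ vanishes only when $\alpha=0$ and the base point lies outside $N_1$. There
$$
Q_\delta=\kappa_\delta=\frac{\Delta\log(1+\delta w)}{2(1+\delta w)}=\tfrac12\delta\,\Delta w+O(\delta^2).
$$
By Lemma~\ref{lem:compact} we can fix $\delta>0$ with $Q_\delta\ge2c_0>0$. Then choose $\epsilon_0$ so small that \eqref{eq:inner} holds and $\epsilon_0^2|\det U_\delta|\le c_0$ on $M\setminus N_3$.
\end{proof}

From now on $(h,X)$ denotes the pair given by Proposition~\ref{prop:pair}.

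\subsection{Conclusion}

In the cusped case $\omega>0$ throughout $N_3$, so all sectional curvatures of $g_\epsilon$ are negative. Since $|V|$ is bounded, $g_\epsilon$ is uniformly equivalent on $N_3$ to the product metric $dt^2+h$. In cases (i) and (ii),
$$
\int_{-\infty}^{\sigma_3}e^u\,d\sigma=\infty,\qquad\int_{-\infty}^{\sigma_3}e^{2u}\,d\sigma<\infty .
$$
Thus $g_\epsilon$ is complete and has finite volume.

In case (i), $\kappa$, $V$, $U$ and $\nabla^2W$ are bounded, and hence so is the curvature. In case (ii), the vertical unit field $-e^{-u}\partial_\sigma$ has divergence $-ve^{-u}$. Integration by parts gives
$$
\int ve^{-u}|\psi|^2\,d\mu\le2\|\psi\|\,\|\nabla\psi\|\qquad(\psi\in C_c^\infty(N_3)),
$$
where here and below norms are taken in $L^2(\mu)$. Since $ve^{-u}\sim\log|\sigma|\to\infty$, the bottom of the spectrum outside a large compact set tends to infinity. The spectrum is therefore discrete \cite{DL}.

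Let $\tau_k=2\pi k/L$. By \eqref{eq:lap}, the functions $e^{\pm i\tau_kt}$ are $L^2$-eigenfunctions with eigenvalue $\lambda_k=\epsilon^2\tau_k^2$. We claim that they span the eigenspace for all but countably many $\epsilon$. An eigenfunction $\psi$ with eigenvalue $\lambda_k$ satisfies
$$
\epsilon^{-2}\int\ip{\nabla\psi}{\nabla\overline{\psi'}}\,d\mu=\int\big(\tau_k^2\,\psi\overline{\psi'}-X\psi\,X\overline{\psi'}\big)\,d\mu
$$
for all $\psi'$ in the Sobolev space $H^1$, which does not depend on $\epsilon$. So for fixed $k$, eigenfunctions belonging to different values of $\epsilon$ have orthogonal vertical gradients. By separability, these gradients can be nonzero for only countably many $\epsilon$. If $\nabla\psi=0$, then $\psi$ is a function of $t$, and the claim follows.

Choose $\epsilon\le\epsilon_0$ outside these countable sets for all $k$. Then any normalized $\phi_k$ is a combination of $e^{\pm i\tau_kt}$, so $|\phi_k|^2\le2/\vol(M)$. In particular no mass escapes to the cusp. Since $\nabla\phi_k=0$, all semiclassical measures of the sequence are carried by $\Lambda$. \qed

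\section{Proof of Theorem~\ref{thm:closed}}

We are now in the closed case. Let $\rho$ be the distance to $\Gamma$ in some fixed metric. Near $\Gamma$ we have $\omega\asymp|z|\asymp\rho$ and $|V|\asymp\rho^2$. Proposition~\ref{prop:pair} therefore gives a constant $c_1>0$ such that
\begin{equation}\label{eq:margin}
Q+\epsilon^2\beta^2\det U\ge c_1(\rho^2\alpha^2+\beta^2)
\end{equation}
on all of $M$, for all real $\alpha,\beta$ and all $\epsilon\le\epsilon_0$.

\subsection{Ergodicity of the flow of $X$}

We use the following special case of the criteria of Burns and Gerber \cite{BG} and Katok and Burns \cite{KB}. \emph{Let $T$ be a smooth area preserving diffeomorphism of a closed surface, and let $O$ be a connected invariant open set of full measure. Suppose that $O$ carries a continuous field $B$ of nondegenerate indefinite quadratic forms with $B(dT\xi)>B(\xi)$ for all $\xi\ne0$. Then $T$ is ergodic.}

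\begin{lem}\label{lem:erg}
The functions $Xb$, $b\in C^\infty(M)$, are dense in the space of functions of mean zero in $L^2(\mu)$.
\end{lem}

\begin{proof}
By \eqref{eq:margin}, $\dot U+U^2$ is positive definite off $\Gamma$. Since $\tr U=0$, this gives $\tr U^2>0$. Hence $B(\xi)=\ip{U\xi}{\xi}$ is nondegenerate and indefinite off $\Gamma$. If a vertical vector $\xi\neq0$ off $\Gamma$ is transported by the flow, then
$$
\frac{d}{dt}B(\xi)=\ip{(\dot U+2U^2)\xi}{\xi}>0 .
$$
The criterion applies to the return map of a fiber, with $O=\Sigma\setminus Z$. So the flow is ergodic. A function orthogonal to every $Xb$ is invariant under the flow, and hence constant.
\end{proof}

\subsection{Changing the volume form}

Write $s=\epsilon^{-2}$, and fix a compact interval $I\subset(\epsilon_0^{-2},\infty)$ of positive length. For a positive function $a$ on $M$, let $g$ be the metric associated with $\epsilon$ and the pair $(a^{-2}h,X)$. Then
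$$
d\vol_g=\epsilon^{-1}a^{-2}d\mu,\qquad s\Delta_g\phi=a^2X(a^{-2}X\phi)+sa^2\Delta\phi .
$$
Substituting $\phi=a\psi$ gives
\begin{equation}\label{eq:conj}
-s\,a^{-1}\Delta_g(a\psi)=-X^2\psi-s\dv(a^2\nabla\psi)+q\psi,
\end{equation}
where
$$
q=aX^2(a^{-1})-s\,a\Delta a .
$$
The potential $q$ destroys the explicit eigenfunctions. To retain good quasimodes, we choose $a$ so that $q$ is cohomologous to a constant.

\begin{prop}\label{prop:a}
For every small $\eta>0$ and every $s\in I$ there are real functions $a,b\in C^\infty(M)$ and a constant $c$ such that $q=c+Xb$ and:
\begin{enumerate}
\item $Xa$ is not identically zero;
\item $a=1$ and $da=0$ on $\Gamma$;
\item $s\mapsto(a,c)$ is continuously differentiable into $C^6(M)\times\R$, and $\|a-1\|_{C^6}+\|\partial_sa\|_{C^6}=O(\eta)$ uniformly on $I$.
\end{enumerate}
\end{prop}

\begin{proof}
Cut $M$ along the fiber $t=0$, and use the flow to identify the result with $\Sigma\times[0,L]$. Then $X=\partial_t$, the set $\Gamma$ becomes $Z\times[0,L]$, and $h$ becomes a family $h_t$ of $G$-invariant metrics with a common area form.

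Fix nonzero smooth functions $\theta_1,\theta_2\ge0$ with disjoint compact supports in $(0,L)$. Fix also a nonzero $G$-invariant $a_2\in C^\infty(\Sigma)$ that vanishes near $Z$. We look for
$$
a=1+\theta_1(t)\,a_1+\eta\,\theta_2(t)\,a_2 ,
$$
with $a_1$ in the space $\mathcal B$ of $G$-invariant functions in $C^{6,1/2}(\Sigma)$ that vanish on $Z$. The expression
$$
\Phi(a_1,c;\eta,s)=\int_0^L(q-c)\,dt
$$
defines, for small $a_1$ and $\eta$, a smooth map into the $G$-invariant part of $C^{4,1/2}(\Sigma)$. We have $\Phi(0,0;0,s)=0$. Since $\int\theta_1''\,dt=0$, the derivative in $(a_1,c)$ at this point is
$$
(a_1,c)\mapsto-sDa_1-Lc,\qquad D=\int_0^L\theta_1(t)\,\Delta_{h_t}\,dt .
$$
The operator $D$ is elliptic, is in divergence form for the common area form, and commutes with $G$. Its kernel consists of the constants, and its range of the functions of mean zero. As $G$ is transitive on $Z$, every invariant function differs from an element of $\mathcal B$ by a unique constant. The derivative is therefore an isomorphism.

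The implicit function theorem gives a solution $(a_1,c)$ of $\Phi=0$ that is smooth in $(\eta,s)$ and vanishes for $\eta=0$. This proves (3). The equation $\Phi=0$ is a quasilinear elliptic equation for $a_1$ with smooth coefficients, so $a_1$ is smooth. Property (1) holds because of the term $\eta\theta_2a_2$. At each point of $Z$, the function $a_1$ is invariant under a rotation of order $3$. Hence $da_1=0$ there, which gives (2).

Finally, put $b=\int_0^t(q-c)\,dt$. Since $q=0$ near the cut and $\Phi=0$, we have $b=-ct$ near $t=0$ and $b=-c(t-L)$ near $t=L$. So $b$ is smooth on $M$.
\end{proof}

\begin{lem}\label{lem:curv}
If $\eta$ is small, then $g$ satisfies part (1) of Theorem~\ref{thm:closed} for all $s\in I$.
\end{lem}

\begin{proof}
Put $r=-X\log a$. By Proposition~\ref{prop:a}, and since $X$ is tangent to $\Gamma$,
$$
a-1,\ r,\ Xr=O(\eta\rho^2),\qquad\nabla a,\ \nabla r=O(\eta\rho).
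$$
Replacing $h$ by $a^{-2}h$ replaces $U$ by $U+r\,\mathrm{Id}$. In the frame $ae,ae'$, the coefficients in \eqref{eq:sec} become
\begin{align*}
R_1+Xr+2r\ip{Ue}{e}+r^2&=R_1+O(\eta\rho^2),\\
aR_2+O(|\nabla a|+|\nabla r|)&=R_2+O(\eta\rho),
\end{align*}
while $\kappa$ and $\det U$ change by $O(\eta)$. The left side of \eqref{eq:margin} thus changes by $O(\eta)(\rho^2\alpha^2+\beta^2)$. For small $\eta$ we obtain $-\sec\ge\frac12c_1(\rho^2\alpha^2+\beta^2)$. This is positive unless $\rho=\beta=0$, that is, unless the plane contains a tangent line of $\Gamma$. The components of $\Gamma$ are orbits of $X$, and so they are closed geodesics.
\end{proof}

\subsection{Quasimodes}

Consider the self-adjoint operator
$$
P_s=-X^2-s\dv(a^2\nabla\,\cdot\,)+q-c
$$
on $L^2(\mu)$. By \eqref{eq:conj}, it is unitarily equivalent to $-s\Delta_g-c$. The mean spacing of its eigenvalues near $\tau_k^2=(2\pi k/L)^2$ is of order $1/k$.

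\begin{prop}\label{prop:quasi}
For each $s\in I$, the distance from $\tau_k^2$ to the spectrum of $P_s$ is $o(1/k)$ as $k\to\infty$.
\end{prop}

\begin{proof}
With $\tau=\tau_k$ we have
$$
(P_s-\tau^2)(e^{i\tau t}\psi)=e^{i\tau t}(P_s\psi-2i\tau X\psi).
$$
Take $\psi=1+(2i\tau)^{-1}b+(2i\tau)^{-2}b_2$, where $b_2$ is smooth and independent of $k$. Since $P_s1=Xb$,
$$
P_s\psi-2i\tau X\psi=\frac{P_sb-Xb_2}{2i\tau}+\frac{P_sb_2}{(2i\tau)^2}.
$$
Now $\int P_sb\,d\mu=\int b\,Xb\,d\mu=0$. By Lemma~\ref{lem:erg}, we can choose $b_2$ so that $\|P_sb-Xb_2\|$ is as small as we please. Since $\|\psi\|^2\to\mu(M)$, the spectral theorem gives the result.
\end{proof}

\subsection{Spectral flow}

Let $E_1(s)\le E_2(s)\le\cdots$ be the eigenvalues of $P_s$. Its quadratic form
$$
p_s(\psi)=\|X\psi\|^2+s\|a\nabla\psi\|^2+\int(q-c)|\psi|^2\,d\mu
$$
is continuously differentiable in $s$ as a bounded form on $H^1(M)$. Fix $\eta$ so small that Lemma~\ref{lem:curv} applies and $\partial_s(sa^2)\ge\frac12$ on $I$.

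By the minimax principle each $E_j$ is Lipschitz, so at almost every $s$ all of them are differentiable. At any $s$, the one-sided derivatives of the $E_j$ that meet at a given eigenvalue are the eigenvalues of $\partial_sp_s$ on the eigenspace. They occur in increasing order on the right and in decreasing order on the left. So at a point of differentiability, $\partial_sp_s$ is scalar on each eigenspace. It follows that for almost every $s$, and for \emph{every} unit eigenfunction $\psi$ with eigenvalue $E_j(s)$,
\begin{equation}\label{eq:HF}
E_j'(s)=\partial_sp_s(\psi)\ge\tfrac12\|\nabla\psi\|^2-C,
\end{equation}
with $C$ independent of $s$ and $j$.

\begin{prop}\label{prop:flow}
For almost every $s\in I$,
$$
\liminf_{j\to\infty}E_j'(s)/E_j(s)\le0 .
$$
\end{prop}

\begin{proof}
Suppose not. Then there are a set $J\subset I$ of positive measure and constants $\vartheta,E_*>0$ such that $E_j'(s)\ge\vartheta E_j(s)$ whenever $s\in J$ and $E_j(s)\ge E_*$. By Egorov's theorem on almost uniform convergence, we may shrink $J$ so that Proposition~\ref{prop:quasi} holds uniformly on it. Thus there are intervals $\Omega_k$, centered at $\tau_k^2$ and of length $o(1/k)$, that contain an eigenvalue of $P_s$ for every $s\in J$. Put
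$$
S_k^\pm=\sum_j\int_I\mathbf 1_{\Omega_k}(E_j(s))\,\max(\pm E_j'(s),0)\,ds .
$$
Restricting the integral to $J$ shows that $S_k^+\gg k^2$.

By the chain rule, each $j$ contributes at most $|\Omega_k|$ to $S_k^+-S_k^-$. Comparing $P_s$ with a fixed Laplacian and using Weyl's law, we see that only $O(k^3)$ indices contribute. Hence
$$
S_k^+-S_k^-\le o(k^2).
$$
It therefore suffices to show that $S_k^-=O(k)$.

Suppose that $E_j(s)\in\Omega_k$ and $E_j'(s)<0$. By \eqref{eq:HF}, $|E_j'(s)|\le C$, and a corresponding unit eigenfunction satisfies $\|\nabla\psi\|^2\le2C$. It also satisfies $\|X\psi\|^2=O(k^2)$. We show that an orthonormal family of such functions has $O(k)$ members.

Work again on $\Sigma\times[0,L]$, where the metrics $h_t$ are uniformly equivalent. Let $K$ be a large integer, and divide $[0,L]$ into $Kk$ equal intervals. Let $\Pi$ be the orthogonal projection onto the span of the products of their indicator functions with the first $K$ eigenfunctions of $(\Sigma,h_0)$. If $\ell_K$ is the next eigenvalue of $(\Sigma,h_0)$, the Poincar\'e inequality gives
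$$
\|\psi-\Pi\psi\|^2\ll(Kk)^{-2}\|X\psi\|^2+\ell_K^{-1}\|\nabla\psi\|^2 .
$$
For a suitable $K$, independent of $k$ and $s$, we get $\|\Pi\psi\|^2\ge\frac12$. Since $\Pi$ has rank $K^2k$, the family has at most $2K^2k$ members. Thus $S_k^-=O(k)$, which is a contradiction.
\end{proof}

\subsection{Conclusion}

Fix $s$ for which both \eqref{eq:HF} and Proposition~\ref{prop:flow} hold, and let $g$ be the corresponding metric. Part (1) of the theorem is Lemma~\ref{lem:curv}.

Along a subsequence of $j$ we have $\|\nabla\psi\|^2=o(E_j)$, uniformly over unit vectors $\psi$ in the eigenspace. The normalized eigenfunctions of $g$ with eigenvalue $\lambda_j=\epsilon^2(E_j+c)$ are the functions $\phi_j=\epsilon^{1/2}a\psi$. They satisfy
$$
\|\nabla\phi_j\|^2=o(\lambda_j).
$$
Every semiclassical measure of such a sequence is therefore carried by the unit covectors that annihilate the fibers, that is, by $\Lambda$. It is invariant under the geodesic flow, so its projection to $M$ is invariant under the flow of $X$. Hence
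$$
\int_M(XF_0)\,|\phi_j|^2\,d\vol_g\longrightarrow0\qquad\text{for all }F_0\in C^\infty(M).
$$
For $F_0=-X(a^{-2})$, integration by parts and Proposition~\ref{prop:a}(1) give
$$
\int_MXF_0\,d\vol_g=\epsilon^{-1}\int_M|X(a^{-2})|^2\,d\mu>0 .
$$
A constant multiple of $XF_0$ is the required function $F$. \qed

\section{Proof of Theorem~\ref{thm:uniform}}

Let $\chi\in C^\infty(M)$ equal $|z|^2$ near $\Gamma$. The curvature of a plane $\Pi$ in the metric $e^{2\delta\chi}g$ is
$$
e^{-2\delta\chi}\big(\sec_g(\Pi)-\delta\,\tr_\Pi\operatorname{Hess}_g\chi+O(\delta^2)\big).
$$
We have $\sec_g\le0$, with equality only at points of $\Gamma$. At these points $\operatorname{Hess}_g\chi$ is positive semidefinite of rank two, so its trace on every plane is positive. By Lemma~\ref{lem:compact}, $e^{2\delta\chi}g$ has strictly negative curvature for all small $\delta>0$.

Spectral projections depend continuously on the metric. So for each eigenvalue $\lambda_j$ of Theorem~\ref{thm:closed} we can choose such a $\delta_j<1/j$ for which $g_j=e^{2\delta_j\chi}g$ has a normalized eigenfunction that lies within $1/j$ in $L^2$ of the $\lambda_j$-eigenspace of $g$ and has eigenvalue at least $\lambda_j-1$. Part (2) of Theorem~\ref{thm:closed} holds for every choice of unit vectors in these eigenspaces, and the theorem follows. \qed

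\begin{thebibliography}{99}

\bibitem{An} N.~Anantharaman. Entropy and the localization of eigenfunctions. {\em Ann. of Math. (2)}, 168:435--475, 2008.

\bibitem{BB} W.~Ballmann and M.~Brin. On the ergodicity of geodesic flows. {\em Ergodic Theory Dynam. Systems}, 2:311--315, 1982.

\bibitem{Berry} M.~V. Berry. Regular and irregular semiclassical wavefunctions. {\em J. Phys. A}, 10:2083--2091, 1977.

\bibitem{Burns} K.~Burns. Hyperbolic behaviour of geodesic flows on manifolds with no focal points. {\em Ergodic Theory Dynam. Systems}, 3:1--12, 1983.

\bibitem{BG} K.~Burns and M.~Gerber. Continuous invariant cone families and ergodicity of flows in dimension three. {\em Ergodic Theory Dynam. Systems}, 9:19--25, 1989.

\bibitem{CT} J.~W. Cannon and W.~P. Thurston. Group invariant Peano curves. {\em Geom. Topol.}, 11:1315--1355, 2007.

\bibitem{Don} H.~Donnelly. Quantum unique ergodicity. {\em Proc. Amer. Math. Soc.}, 131:2945--2951, 2003.

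\bibitem{DL} H.~Donnelly and P.~Li. Pure point spectrum and negative curvature for noncompact manifolds. {\em Duke Math. J.}, 46:497--503, 1979.

\bibitem{DJN} S.~Dyatlov, L.~Jin, and S.~Nonnenmacher. Control of eigenfunctions on surfaces of variable curvature. {\em J. Amer. Math. Soc.}, 35:361--465, 2022.

\bibitem{FND} F.~Faure, S.~Nonnenmacher, and S.~De~Bi\`evre. Scarred eigenstates for quantum cat maps of minimal periods. {\em Comm. Math. Phys.}, 239:449--492, 2003.

\bibitem{GK} M.~Gerber and A.~Katok. Smooth models of Thurston's pseudo-Anosov maps. {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 15:173--204, 1982.

\bibitem{Has} A.~Hassell. Ergodic billiards that are not quantum unique ergodic. With an appendix by A.~Hassell and L.~Hillairet. {\em Ann. of Math. (2)}, 171:605--618, 2010.

\bibitem{Kat} A.~Katok. Bernoulli diffeomorphisms on surfaces. {\em Ann. of Math. (2)}, 110:529--547, 1979.

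\bibitem{KB} A.~Katok and K.~Burns. Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems. {\em Ergodic Theory Dynam. Systems}, 14:757--785, 1994.

\bibitem{Kel2} D.~Kelmer. Scarring on invariant manifolds for perturbed quantized hyperbolic toral automorphisms. {\em Comm. Math. Phys.}, 276:381--395, 2007.

\bibitem{Kel1} D.~Kelmer. Arithmetic quantum unique ergodicity for symplectic linear maps of the multidimensional torus. {\em Ann. of Math. (2)}, 171:815--879, 2010.

\bibitem{K} P.~Kurlberg. Bounds on supremum norms for Hecke eigenfunctions of quantized cat maps. {\em Ann. Henri Poincar\'e}, 8:75--89, 2007.

\bibitem{LL} H.~Li and X.~Liu. Physical-space scarring in generic Bunimovich stadia. Preprint, arXiv:2606.02426, 2026.

\bibitem{Lin} E.~Lindenstrauss. Invariant measures and arithmetic quantum unique ergodicity. {\em Ann. of Math. (2)}, 163:165--219, 2006.

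\bibitem{RS} Z.~Rudnick and P.~Sarnak. The behaviour of eigenstates of arithmetic hyperbolic manifolds. {\em Comm. Math. Phys.}, 161:195--213, 1994.

\bibitem{Sound} K.~Soundararajan. Quantum unique ergodicity for $SL_2(\Z)\backslash\mathbf H$. {\em Ann. of Math. (2)}, 172:1529--1538, 2010.

\bibitem{Zeg} A.~Zeghib. Subsystems of Anosov systems. {\em Amer. J. Math.}, 117:1431--1448, 1995.

\bibitem{Zw} M.~Zworski. {\em Semiclassical analysis}. Amer. Math. Soc., Providence, RI, 2012.

\end{thebibliography}

\end{document}
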